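\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\bU}{\mathbf U}
\newcommand{\bS}{\mathbf S}
\newcommand{\bW}{\mathbf W}
\newcommand{\bw}{\mathbf w}
\newcommand{\bL}{\mathbf L}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bN}{\mathbf N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Stable characteristic blowup]{Stable characteristic blowup for focusing wave equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

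\begin{abstract}
We study the focusing wave equation with an odd power in any space dimension, without symmetry and including all energy-supercritical cases. We prove that ODE blowup is not the only stable singularity. There is a second one, a smooth crease of characteristic points along which a positive and a negative sheet of ODE blowup meet and the self-similar rate fails by a logarithm. As a consequence we determine the entire blowup surface for generic periodic data of large amplitude, and for all small perturbations of generic plane-symmetric data of any size. It consists of smooth ODE sheets and smooth creases only.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Focusing wave equation}
Let $d\ge1$ and let $p\ge3$ be an odd integer. Our subject is the equation
\begin{align}\label{nlw}
\Box u+u^p=0,\qquad \Box:=-\partial_t^2+\Delta_x,
\end{align}
for a real function of $X=(t,x)\in\R^{1+d}$. We put
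\[
a:=\frac2{p-1}\in(0,1],\qquad \kappa:=\big(a(a+1)\big)^{a/2}.
\]
The equation is energy-supercritical if $d>2a+2$, which for the cubic power means $d\ge5$.

A \emph{frame} with vertex $X_0$ is a map $\Theta(X)=X_0+\lambda\Lambda X$, where $\lambda>0$ and $\Lambda$ is a Lorentz transformation that preserves the direction of time. Frames act on solutions by
\[
u_\Theta:=\lambda^a\,u\circ\Theta .
\]

\subsection{Blowup solutions}
The basic singular solution is the ODE blowup $\kappa(-t)^{-a}$. Write $x=(x_1,y)\in\R\times\R^{d-1}$. On the backward light-cone $K:=\{|x|<-t\}$ we use the coordinates
\begin{align}\label{coord}
t=-\sigma\cosh\xi,\qquad x_1=\sigma\sinh\xi,\qquad y=\sigma\eta,\qquad \sigma=e^{-\tau}.
\end{align}
Here $\tau,\xi\in\R$ and $\eta$ lies in the unit ball $\mathbb B$ of $\R^{d-1}$. If $d=1$, the variables $y$ and $\eta$ are absent. A boost of rapidity $\zeta$ in the $x_1$-direction turns the ODE blowup into
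\[
\kappa(-t\cosh\zeta-x_1\sinh\zeta)^{-a}=\sigma^{-a}Q(\xi-\zeta),\qquad Q:=\kappa\sech^a .
\]
In one dimension, Merle and Zaag \cite{MZ12a} discovered singularities at which $\sigma^au$ splits into several copies of the soliton $Q$. For two copies the limiting shape is
\begin{align}\label{Sstar}
S_*(\tau,\xi):=Q(\xi-\zeta(\tau))-Q(\xi+\zeta(\tau)),\qquad \zeta(\tau):=\frac1{2a}\log(c_p\tau),
\end{align}
where $c_p>0$ is a constant determined by C\^ote and Zaag \cite{CZ}, see Theorem \ref{MZ} below.

\subsection{The Cauchy problem}
We prescribe smooth data $u[0]=(u,\partial_tu)|_{t=0}$. Neighbourhoods of data always refer to the usual topology of $C^\infty(\R^d)^2$, so they restrict finitely many derivatives on a bounded set. The union of all backward light-cones on which a smooth solution exists is a set
\[
\Omega=\{0\le t<T(x)\},
\]
where $T$ is either identically infinite or $1$-Lipschitz \cite{Al}. In the second case $u$ \emph{blows up}, and the graph $\Sigma$ of $T$ is its \emph{blowup surface}. The point of $\Sigma$ above $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\theta|x-x_0|$ near $x_0$ for some $\theta<1$, and \emph{characteristic} otherwise.

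Numerical experiments \cite{BCT} indicate that the first singularity of a generic solution is an ODE blowup. To understand the solution, however, one has to know all of $\Sigma$, and here ODE blowup cannot be the whole answer. A solution may tend to $+\infty$ on one part of $\Sigma$ and to $-\infty$ on another. We ask what happens in between, whether it is stable, and whether anything else occurs.

\subsection{Related results}
The stability of ODE blowup inside a light-cone was established by Donninger and Sch\"orkhuber in three dimensions \cite{DS12,DS16} and by Merle and Zaag for subconformal powers \cite{MZ15}. Chatzikaleas and Donninger \cite{CD} treated the cubic equation without symmetry for $d\in\{5,7,9,11,13\}$, and their paper was our starting point. Ostermann \cite{Os} then covered all $d$ and $p$. Recently, Kadar and Li \cite{KL} proved that whole spacelike pieces of ODE blowup surfaces are stable and remain smooth; see also \cite{Ki}. For $d\le3$, Caffarelli and Friedman \cite{CF} obtained a spacelike $C^1$ blowup surface under sign and monotonicity conditions. All these results concern non-characteristic points. So does the self-similar solution of Glogi\'c and Schö\-rkhuber \cite{GS}, which has an unstable direction.

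Characteristic points are well understood for $d=1$ \cite{MZ07,MZ08,MZ12a,MZ12b,CZ}, and for radial solutions away from the origin up to the conformal power \cite{MZ11}. They are isolated, each carries $n\ge2$ solitons of alternating signs, and every $n$ occurs. In these settings a sign argument shows that the \emph{existence} of a characteristic point survives perturbations, but it gives no control of $n$. In two dimensions, Merle and Zaag \cite{MZ18} constructed a symmetric subconformal solution whose blowup surface is a pyramid with a characteristic tip. The analysis in these works rests on a Lyapunov functional that is lost above the conformal power; see the survey \cite{Za}. We know of no earlier result, for any $p$ and any $d\ge2$, on the stability of the structure of a characteristic point under non-symmetric perturbations.

\section{The main result}

We first name the singularities. For a frame $\Theta$ let $K_\Theta:=K\cap\Theta^{-1}(\{t\ge0\})$. If the vertex of $\Theta$ lies on $\Sigma$, then $u_\Theta$ is defined on $K_\Theta$.

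\begin{definition}\label{defn}
A \emph{profile} is a function $S(\tau,\xi)=\sum_{i=1}^n\epsilon_iQ(\xi-\zeta_i(\tau))$, $\tau\ge1$, with $n\ge1$, signs $\epsilon_i$, and smooth centres such that $\dot\zeta_i\to0$ and $\zeta_{i+1}-\zeta_i\to\infty$ as $\tau\to\infty$. A solution $u$ \emph{has the profile $S$} in a frame $\Theta$ with vertex $X_0\in\Sigma$ if $\sigma^au_\Theta$ is bounded on $K_\Theta$ and
\[
\lim_{\tau\to\infty}\ \sup_{K_\Theta\cap\{\sigma=e^{-\tau}\}}\big|\sigma^au_\Theta-S\big|=0 .
\]
We call $X_0$ a positive or negative \emph{ODE point} if this holds in some frame with $S=Q$ or $S=-Q$, and a \emph{crease point} if it holds with $S=S_*$.
\end{definition}

Our first theorem says that both types are stable, and that the behaviour in a single cone determines a full neighbourhood in the blowup surface.

\begin{theorem}\label{local}
Let $X_0=(T(x_0),x_0)$ be an ODE point or a crease point of $u$, with corresponding frame $\Theta$. There are neighbourhoods $O$ of $x_0$ and $\mathcal V$ of $u[0]$ such that every solution $\tilde u$ with $\tilde u[0]\in\mathcal V$ blows up, and the part $\tilde\Sigma_O$ of its blowup surface above $O$ has the following structure.
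\begin{enumerate}
\item[(i)] If $X_0$ is an ODE point, then $\tilde\Sigma_O$ consists of ODE points of the same sign. The function $\tilde T\in C^\infty(O)$ depends continuously on the data, $|\nabla\tilde T|<1$, and
\[
(\tilde T(x)-t)^a\,\tilde u(t,x)\to\pm\kappa\big(1-|\nabla\tilde T(x)|^2\big)^{a/2}\qquad\text{as }t\uparrow\tilde T(x).
\]
\item[(ii)] If $X_0$ is a crease point, then the crease points in $\tilde\Sigma_O$ form a non-empty smooth spacelike submanifold $\tilde\Gamma$ of dimension $d-1$. In the frame $\Theta$ it is a graph over the $y$-variables, which depends continuously on the data in $C^\infty$. All other points of $\tilde\Sigma_O$ are ODE points, positive on one side of $\tilde\Gamma$ and negative on the other. Every point of $\tilde\Gamma$ is the vertex of a frame $\tilde\Theta$ such that
\begin{align}\label{rate}
\sigma^a\,|\tilde u_{\tilde\Theta}-u_\Theta|\le\sigma^{a/2}\qquad\text{in $K$ near the origin.}
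\end{align}
Finally, in the frame $\Theta$ the crease of $u$ is tangent to $\{t=x_1=0\}$, and the blowup surface $t=T_\Theta(x_1,y)$ satisfies
\begin{align}\label{corner}
T_\Theta(x_1,0)=-|x_1|+\frac{(2+o(1))\,|x_1|}{\big(c_p\,\big|\log|x_1|\big|\big)^{\frac{p-1}2}}\qquad\text{as }x_1\to0 .
\end{align}
\end{enumerate}
In particular, ODE points are non-characteristic and crease points are characteristic.
\end{theorem}

Our main theorem describes whole blowup surfaces. Let $\mathcal O\subset C^\infty(\mathbb T^d)^2$ be the set of periodic data whose solution blows up and has only ODE points and crease points. For such data, Theorem \ref{local} shows that the characteristic points lie above a smooth closed hypersurface $\mathcal S\subset\mathbb T^d$, possibly empty, and that $\Sigma$ is smooth and spacelike elsewhere.

\begin{theorem}\label{main}
Let $d\ge1$ and let $p\ge3$ be odd. The set $\mathcal O$ is open, and $\mathcal S$ depends continuously on the data in $\mathcal O$. Moreover:
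\begin{enumerate}
\item[(a)] Let $f,g\in C^\infty(\mathbb T^d)$ and suppose that $0$ is a regular value of $f$. Then $(Af,Ag)\in\mathcal O$ for all sufficiently large $A$. The hypersurface $\mathcal S$ is a normal graph over $\{f=0\}$ of height $O(A^{-\frac{p-1}{p+1}})$.
\item[(b)] Let $f,g\in C^\infty(\mathbb T^d)$ depend only on $x_1$. Then, for all but countably many $s\in\R$, either the solution with data $(f+s,g)$ is global or $(f+s,g)\in\mathcal O$.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis in (a) holds on an open and dense set of pairs $(f,g)$. Periodicity serves only to provide compactness. For non-periodic data, the same proof shows that for large $A$ there are only ODE points and crease points above any given compact set on which $|f|+|\nabla f|>0$. Part (b) shows that among all the singularities found in one dimension, exactly those with one or two solitons are stable.
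\end{remark}

\begin{remark}
Evaluating \eqref{Sstar} at $\xi=\zeta(\tau)$ gives
\[
\|u_\Theta(t,\cdot)\|_{L^\infty(|x|<|t|)}\gtrsim|t|^{-a}\big|\log|t|\big|^{1/2}
\]
at a crease point. Hence the self-similar rate in light-cones fails for an open set of data. By \eqref{corner}, a crease point is never a first singularity.
\end{remark}

\begin{remark}
We do not prove that $\mathcal O$ is dense among all blowup data when $d\ge2$. Part (i) of Theorem \ref{local} is essentially known \cite{KL,Os}. We include it because it comes out of the same argument and is needed for (ii).
\end{remark}

\begin{remark}
The two solitons in \eqref{Sstar} approach the speed of light in opposite directions. Their norms in the usual similarity coordinates diverge, and there is no static solution to linearize around. We work instead with a norm that is invariant under boosts in $x_1$ and carries all high regularity in $\eta$. Modulo rapidly decaying terms, the problem then reduces to a damped Klein--Gordon equation on the line, whatever the dimension. Two-solitons of that equation are studied in \cite{CMYZ,IN}. The removal of instabilities by adjusting symmetry parameters follows \cite{DS16,CD}, and Proposition \ref{linear}(a) is in the spirit of the determining modes of \cite{FP}.
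\end{remark}

\section{Formulation as a first-order system in time}\label{sec:system}

\subsection{First-order system}
Put $v:=-t-x_1=e^{-\tau-\xi}$, $\bar v:=-t+x_1=e^{-\tau+\xi}$ and $D:=\partial_\tau+\eta\cdot\nabla_\eta$. Then
\begin{align}\label{deriv}
\partial_v=-\tfrac12e^{\tau+\xi}(D+\partial_\xi),\qquad
\partial_{\bar v}=-\tfrac12e^{\tau-\xi}(D-\partial_\xi),\qquad
\nabla_y=e^\tau\nabla_\eta .
\end{align}
For $U=\sigma^au$, equation \eqref{nlw} therefore reads $(D+a)^2U=\Delta_{\xi,\eta}U+U^p$ on the cylinder $\mathcal C:=\R\times\mathbb B$.

The level sets of $\tau$ are unbounded, so we feed in the Cauchy data through a source term. Fix a solution $u$ and a frame $\Theta$ with vertex on $\Sigma$. Enlarging $\lambda$ shifts $\tau$ by a constant and does not affect Definition \ref{defn}. We may thus assume $K_\Theta\subset\{\sigma<\frac12\}$. Choose $\delta>0$ so small that $u$ is smooth near $\Theta(\overline K)\cap\{0\le t\le3\delta\}$. Let $\hat u:=\chi(t)u$, where $\chi$ is smooth, vanishes for $t\le\delta$ and equals $1$ for $t\ge2\delta$. Then $\mathcal F:=-\Box\hat u-\hat u^p$ is supported in $\{\delta\le t\le2\delta\}$. The pair
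\[
\bU=(U_1,U_2),\qquad U_1:=\sigma^a\hat u_\Theta,\qquad U_2:=(D+a)U_1,
\]
solves
\begin{align}\label{system}
\partial_\tau\bU=\bL\bU+(0,U_1^p)+\bF,\qquad\bU(0)=0,
\end{align}
where
\[
\bL\bw:=\begin{pmatrix}w_2-aw_1-\eta\cdot\nabla_\eta w_1\\ \Delta_{\xi,\eta}w_1-aw_2-\eta\cdot\nabla_\eta w_2\end{pmatrix},
\qquad
\bF=\bF[u,\Theta]:=\begin{pmatrix}0\\(\lambda\sigma)^{a+2}\mathcal F\circ\Theta\end{pmatrix}.
\]

With the same $\chi$, the source $\bF[\tilde u,\tilde\Theta]$ is defined for all data near $u[0]$ and all frames near $\Theta$, whether or not the vertex lies on $\tilde\Sigma$. On its support $e^{-\tau}\cosh\xi\simeq1$, which confines $\xi$ to a set of bounded measure. Moreover, $\partial_\tau,\partial_\xi,\nabla_\eta$ are Cartesian vector fields with bounded coefficients there. Local well-posedness thus gives the following.
\begin{itemize}
\item[(F1)] All derivatives of $e^{2\tau}\bF[\tilde u,\tilde\Theta]$ with respect to $\tau,\xi,\eta$ and $\tilde\Theta$ are bounded in $L^2(\mathcal C)$ and depend continuously on $(\tilde u[0],\tilde\Theta)$, uniformly for $\tau\ge0$.
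\end{itemize}
The boundary $|\eta|=1$ is an outflow null boundary. By finite speed of propagation, energy estimates and Moser's inequality, we have the usual local theory.
\begin{itemize}
\item[(F2)] Problem \eqref{system} has a unique maximal solution on an interval $[0,\tau_*)$. It is smooth up to $|\eta|=1$, has compact support in $\xi$, and continues as long as $U_1$ is bounded. On compact $\tau$-intervals it depends smoothly on the source.
\end{itemize}
The set $K\cap\{\tau<\tau_*\}$ contains the past of each of its points. By uniqueness and the maximality of $\tilde\Omega$, the function $\tilde u_{\tilde\Theta}$ is therefore defined on $K_{\tilde\Theta}\cap\{\tau<\tau_*\}$, and the solution in (F2) is the one obtained from it.

\subsection{Function spaces}
Let $\|\cdot\|_0$ be the norm of $H^1(\mathcal C)\times L^2(\mathcal C)$. We fix
\[
k:=d+5,\qquad\omega:=a/2,
\]
and let $\cH$ be the space with norm
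\[
\|\bw\|:=\sum_{|\beta|\le k}\|\partial_\eta^\beta\bw\|_0 .
\]
This norm is invariant under translations in $\xi$. For scalar functions we use $Y:=L^2_\xi H^k_\eta$, $M:=L^\infty_\xi H^k_\eta$ and $\mathcal A:=\{w\in Y:\nabla_{\xi,\eta}w\in Y\}$, so that $\cH=\mathcal A\times Y$. Since $k>\frac{d-1}2$, the algebra property and Moser's inequality on $\mathbb B$ yield
\begin{align}\label{algebra}
\|w\|_{L^\infty}\lesssim\|w\|_M\lesssim\|w\|_{\mathcal A},\qquad
\|Vw\|_Y\lesssim\|V\|_M\|w\|_Y,\qquad
\|w^j\|_Y\lesssim_j\|w\|_{L^\infty}^{j-1}\|w\|_Y .
\end{align}
Both $M$ and $\mathcal A$ are algebras.

\section{The linear evolution in the backward light-cone}

On an interval $I=[\tau_0,\tau_1]$ we consider
\begin{align}\label{lin}
\partial_\tau\bw=\bL\bw+(0,Vw_1)+\bG,\qquad V\in C(I;M),\quad\bG\in C(I;\cH).
\end{align}
The energy inequality \eqref{energy} below shows that the free flow of smooth data extends to a semigroup $e^{\tau\bL}$ on $\cH$. Solutions $\bw\in C(I;\cH)$ are understood in the sense of Duhamel's formula.

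Given $n\ge0$ smooth centres $\zeta_i(\tau)$, put $V_0:=p\sum_{i=1}^nQ^{p-1}(\xi-\zeta_i)$. We call $V$ \emph{$\varepsilon$-admissible} if
\[
\|V-V_0\|_M\le\varepsilon,\qquad|\dot\zeta_i|\le\varepsilon,\qquad\zeta_{i+1}-\zeta_i\ge1/\varepsilon\qquad\text{on }I .
\]
A \emph{weight} is a continuous function $\varpi>0$ with $\varpi(\tau_0)=1$ such that $e^{\omega\tau}\varpi(\tau)$ is non-decreasing. We write $[h]:=\sup_I\|h\|/\varpi$ for $\cH$-valued $h$, and likewise for scalars.

\begin{prop}\label{linear}
There are $\varepsilon,R,C>0$, depending only on $n,p,d$, such that every solution of \eqref{lin} with $\varepsilon$-admissible $V$ satisfies the following.
\begin{enumerate}
\item[(a)] Let $\rho(\tau)$ be the supremum of $|w_1(\tau)|$ over the \emph{core} $\bigcup_i\{|\xi-\zeta_i(\tau)|\le R,\ |\eta|\le\frac12\}$, with $\rho=0$ if $n=0$. Then, for every weight,
\[
[\bw]\le C\big(\|\bw(\tau_0)\|+[\bG]+[\rho]\big).
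\]
\item[(b)] There are linear maps $\ell_\tau:\cH\to\R^{n(d+1)}$ of norm at most $C$, depending only on the $\zeta_i(\tau)$, such that for $\varpi=e^{\gamma(\tau-\tau_0)}$ with $\gamma\in\{-\omega,\frac12\}$,
\[
[\bw]\le C\Big(\|\bw(\tau_0)\|+[\bG]+\frac{|\ell_{\tau_1}\bw(\tau_1)|}{\varpi(\tau_1)}\Big).
\]
\end{enumerate}
\end{prop}

The rest of this section is the proof. By \eqref{algebra}, the term $(V-V_0)w_1$ can be put into $\bG$ and absorbed at the end. So we take $V=V_0$, and by density we assume that $\bw$ is smooth. We often use that $h'\le-\omega'h+r$, with $h,r\ge0$ and $\omega'>\omega$, implies
\begin{align}\label{gron}
[h]\le h(\tau_0)+\frac{[r]}{\omega'-\omega}.
\end{align}
Put $e_j:=\sum_{|\beta|=j}\|\partial^\beta_\eta\bw\|_0$. We estimate $[e_j]$ by descending induction on $j$.

\subsection{Derivatives of top order}
Integration by parts gives
\begin{align}\label{energy}
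\begin{split}
(\bL\bw|\bw)_0={}&\big(\tfrac{d-1}2-a\big)\|\bw\|_0^2-\|\nabla_\eta w_1\|_{L^2}^2+\int_{\mathcal C}w_1w_2\\
&+\int_{\partial\mathcal C}\Big(w_2\,\eta\cdot\nabla_\eta w_1-\tfrac12\big(|\nabla_{\xi,\eta}w_1|^2+w_1^2+w_2^2\big)\Big)\le\tfrac d2\|\bw\|_0^2 .
\end{split}
\end{align}
We have $\partial_\eta^\beta\bL=(\bL-|\beta|)\partial^\beta_\eta$. The potential $V_0$ does not depend on $\eta$, and $0\le V_0\le7$ for small $\varepsilon$. Since $\frac d2+\frac72-k\le-1$, it follows that $e_k'\le-e_k+\|\bG\|$. Hence
\begin{align}\label{top}
[e_k]\lesssim\|\bw(\tau_0)\|+[\bG].
\end{align}

\subsection{Reduction to the line}
Fix $\psi\in C_c^\infty(\{|\eta|<\frac12\})$ with integral one. For $|\beta|=j<k$ let
\[
\mathbf z(\tau,\xi):=\int\partial_\eta^\beta\bw(\tau,\xi,\eta)\,\psi(\eta)\,d\eta .
\]
Poincar\'e's inequality on $\mathbb B$ gives $\|\partial_\eta^\beta\bw\|_0\lesssim\|\mathbf z\|_{H^1\times L^2(\R)}+e_{j+1}$. With $H:=-\partial_\xi^2-V_0$ we have
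\begin{align}\label{line}
\partial_\tau z_1=z_2-(a+j)z_1+r_1,\qquad\partial_\tau z_2=-Hz_1-(a+j)z_2+r_2 .
\end{align}
Here $\mathbf r$ collects the averages of $\partial_\eta^\beta\bG$ and of the terms containing $\eta\cdot\nabla_\eta$ or $\Delta_\eta$. Thus
\[
|\mathbf r|:=\|\mathbf r\|_{H^1\times L^2(\R)}\lesssim e_{j+1}+\|\bG\| .
\]

\subsection{Spectral analysis}
The operator $-\partial_\xi^2-pQ^{p-1}=-\partial_\xi^2-(a+1)(a+2)\sech^2\xi$ is of P\"oschl--Teller type. Its negative spectrum consists of the simple eigenvalues $-(a+1-m)^2$ for integers $0\le m<a+1$. As $a\le1$, these are $-\mu^2$ with $\mu\in\{a+1,a\}$. Let $\phi_\mu$ be the normalized eigenfunctions, which are multiples of $\sech^{a+1}$ and $Q'$. Set
\[
\phi_{i\mu}:=\phi_\mu(\cdot-\zeta_i),\qquad P:=\sum_{i,\mu}\mu^2\langle\cdot,\phi_{i\mu}\rangle\phi_{i\mu},
\]
with the inner product of $L^2(\R)$.

For $n\le1$ we have $H+P\ge0$. For $n\ge2$, take a partition $\sum_i\theta_i^2=1$ with $\theta_i=1$ on $|\xi-\zeta_i|\le\frac1{3\varepsilon}$ and $|\theta_i'|\lesssim\varepsilon$, and apply the case $n=1$ to each $\theta_iz$. The IMS localization formula and the decay of $Q$ and $\phi_\mu$ give $H+P\ge-o(1)$ as $\varepsilon\to0$.

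Let $b:=a/8$ and take $\varepsilon$ so small that $H+P+b^2\ge b^2/4$. Then
\[
E:=\|z_2\|_{L^2}^2+\langle(H+P+b^2)z_1,z_1\rangle\simeq\|\mathbf z\|^2_{H^1\times L^2},
\]
and \eqref{line} implies
\[
E'=-2(a+j)E+2\langle(P+b^2)z_1,z_2\rangle+O(\varepsilon)E+O\big(|\mathbf r|\sqrt E\big).
\]
Since $2b^2|\langle z_1,z_2\rangle|\le2bE$, we obtain
\[
(\sqrt E)'\le-\tfrac{3a}4\sqrt E+C\Big(|\mathbf r|+\sum_{i,\mu}|\langle z_1,\phi_{i\mu}\rangle|\Big).
\]
Let $m_j$ be the sum of $|\langle z_1,\phi_{i\mu}\rangle|$ over $i$, $\mu$ and $|\beta|=j$. By \eqref{gron},
\begin{align}\label{descent}
[e_j]\lesssim\|\bw(\tau_0)\|+[\bG]+[e_{j+1}]+[m_j],\qquad0\le j<k .
\end{align}

\begin{proof}[Proof of Proposition \ref{linear}]
(a) We have $z_1=(-1)^j\int w_1\,\partial^\beta\psi\,d\eta$. Splitting the $\xi$-integral at $|\xi-\zeta_i|=R$ gives
\[
m_j\lesssim\rho+e_j\max_\mu\|\phi_\mu\|_{L^2(|\xi|>R)} .
\]
For large $R$ the last term is absorbed in \eqref{descent}. The claim follows by induction from \eqref{top}.

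(b) The coefficients $c^\pm:=\langle\mu z_1\pm z_2,\phi_{i\mu}\rangle$ control $m_j$. As $\varepsilon\to0$, the $L^2$-norms of $(H+\mu^2)\phi_{i\mu}$ and $\partial_\tau\phi_{i\mu}$ tend to zero. So \eqref{line} gives
\[
\big|\dot c^\pm-(\pm\mu-a-j)c^\pm\big|\le C|\mathbf r|+o(1)\,e_j .
\]
The exponents $\pm\mu-a-j$ are
\[
1-j,\qquad-j,\qquad-2a-j,\qquad-2a-1-j .
\]
None of them equals $\gamma$, and all the negative ones are smaller than $-\omega$. For each $i$ there are $d+1$ coefficients with a non-negative exponent, two with $j=0$ and $d-1$ with $j=1$. Let $\ell_\tau$ be the list of these coefficients.

We integrate backwards from $\tau_1$ if the exponent exceeds $\gamma$, and forwards from $\tau_0$ otherwise. This yields
\[
[m_j]\lesssim\|\bw(\tau_0)\|+\frac{|\ell_{\tau_1}\bw(\tau_1)|}{\varpi(\tau_1)}+[\bG]+[e_{j+1}]+o(1)[e_j].
\]
We insert this into \eqref{descent}, absorb the last term, and conclude by induction.
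\end{proof}

\section{Non-linear estimates}

For a profile $S$ put $\bS:=(S,aS)$. Let $\bU$ solve \eqref{system}. Because $Q''=a^2Q-Q^p$, the difference $\bw=\bU-\bS$ solves \eqref{lin} with $V=pS^{p-1}$ and
\[
\bG=\Big(0,\ (S+w_1)^p-pS^{p-1}w_1-\sum_i\epsilon_iQ^p(\cdot-\zeta_i)\Big)+\bF-\partial_\tau\bS .
\]
This potential is admissible for large $\tau$. By \eqref{algebra} and (F1), as long as $\|w_1\|_{L^\infty}\le1$ we have
\begin{align}\label{Gbound}
\|\bG\|\le C\|w_1\|_{L^\infty}\|\bw\|+\mathcal E(\tau),\qquad\lim_{\tau\to\infty}\mathcal E(\tau)=0 .
\end{align}
The same function $\mathcal E$ serves for all nearby data and frames.

\begin{lemma}\label{upgrade}
If $u$ has the profile $S$ in the frame $\Theta$, then $\bU$ is global and $\|\bU(\tau)-\bS(\tau)\|\to0$.
\end{lemma}

\begin{proof}
The solution is global by (F2). Where $\chi\ne1$ we have $|\xi|\ge\tau-C$, and there both $U_1$ and $S$ tend to zero uniformly. Hence $\|w_1\|_{L^\infty}\to0$.

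Take $\tau_0$ large and apply Proposition \ref{linear}(a) with $\varpi=\theta+(1-\theta)e^{-\omega(\tau-\tau_0)}$, where $0<\theta<1$. The first term in \eqref{Gbound} is absorbed, and $\tau_1\to\infty$ gives
\[
\limsup_{\tau\to\infty}\|\bw\|\lesssim\theta\|\bw(\tau_0)\|+\sup_{\tau\ge\tau_0}\big(\mathcal E+\|w_1\|_{L^\infty}\big).
\]
Let first $\theta\to0$ and then $\tau_0\to\infty$.
\end{proof}

\begin{lemma}\label{smooth}
Let $\bU$ solve \eqref{system} with $\|\bU\|\le C_0$ on $[0,\tau_1]$. Then every derivative of $\bU$ is bounded in $\cH$ on $[0,\tau_1]$. The bounds depend on $C_0$ and on those in (F1), but not on $\tau_1$.
\end{lemma}

\begin{proof}
Proposition \ref{linear}(a) with $n=0$ gives $\|e^{\tau\bL}\|\lesssim e^{-\omega\tau}$. Suppose the $(\xi,\eta)$-derivatives of $\bU$ of order at most $m$ are bounded in $\cH$. As $\mathcal A$ is an algebra, the derivatives of $U_1^p$ of order $m+1$ are bounded in $Y$. Apply $\partial_\xi^l\partial_\eta^\beta$ with $l+|\beta|=m+1$ to \eqref{system}. This replaces $\bL$ by $\bL-|\beta|$, so Duhamel's formula gives the bound at order $m+1$. Derivatives in $\tau$ are recovered from the equation.
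\end{proof}

\section{The symmetry instabilities}\label{sec:sym}

In this section $u$ has the profile $\pm Q$ (so $n=1$) or $S_*$ (so $n=2$) in the frame $\Theta$, and $\bU$ is the corresponding solution of \eqref{system}. By Lemma \ref{upgrade}, the potential $V=pU_1^{p-1}$ is admissible for large $\tau$. Let $\cX$ be the space of $\bw\in C([0,\infty);\cH)$ with
\[
\|\bw\|_\cX:=\sup_{\tau\ge0}e^{\omega\tau}\|\bw(\tau)\|<\infty .
\]
We show that symmetries account for all $n(d+1)$ obstructions to decay in Proposition \ref{linear}(b).

\subsection{The symmetry modes}
Let $Z$ be an infinitesimal symmetry, where the dilation acts as $X\cdot\partial+a$. The pair $\bW_Z$ with first component $\sigma^aZ\hat u_\Theta$ solves \eqref{lin} with zero data and a source $\bF_Z\in\cX$. This source is the derivative of $\bF[u,\cdot]$ at $\Theta$ in the direction $Z$.

We use the boost $\partial_\xi$ and the null rotations
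\[
N_j:=2y_j\partial_v+\bar v\,\partial_{y_j},\qquad\bar N_j:=2y_j\partial_{\bar v}+v\,\partial_{y_j},\qquad1\le j\le d-1 .
\]
Define
\begin{align*}
\mathfrak z&:=\langle\partial_t,\ \partial_\xi,\ N_j+\bar N_j\rangle,&\mathfrak t&:=\langle\partial_{x_1},\partial_{y_j}\rangle&&\text{if }n=1,\\
\mathfrak z&:=\langle\partial_v,\ \partial_{\bar v},\ N_j,\ \bar N_j,\ \partial_\xi,\ X\cdot\partial+a\rangle,&\mathfrak t&:=\langle\partial_{y_j}\rangle&&\text{if }n=2 .
\end{align*}
In both cases $\dim\mathfrak z=n(d+1)$. We split $Z\in\mathfrak z$ into its translation part $Z^{\rm tr}$ and its linear part $Z^{\rm lin}$.

\begin{lemma}\label{modes}
Let $Z\in\mathfrak z$ and $b\in\mathfrak t$ satisfy $\bW_{Z+b}\in\cX$. Then $Z^{\rm tr}=0$. If $b=0$, then $Z=0$.
\end{lemma}

\begin{proof}
Note that $e^{\pm\xi}(aQ\pm Q')=aQ\sech\xi=:q>0$. By \eqref{deriv} and Lemma \ref{upgrade}, the first components of the modes behave as follows in $L^2(\{|\xi-\zeta_i|<1\}\times\mathbb B)$, with $q$ and $Q'$ evaluated at $\xi-\zeta_i$:
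\begin{align}\label{table}
\begin{aligned}
\partial_v&:\ -\tfrac{\epsilon_i}2e^{\tau+\zeta_i}(q+o(1)),&\qquad
\partial_{\bar v}&:\ -\tfrac{\epsilon_i}2e^{\tau-\zeta_i}(q+o(1)),\\
N_j&:\ -\epsilon_ie^{\zeta_i}(\eta_jq+o(1)),&
\bar N_j&:\ -\epsilon_ie^{-\zeta_i}(\eta_jq+o(1)),\\
\partial_\xi&:\ \epsilon_iQ'+o(1),&
\partial_{y_j}&:\ o(e^\tau).
\end{aligned}
\end{align}
The dilation gives $-\partial_\tau U_1=aU_1-U_2+\eta\cdot\nabla_\eta U_1=o(1)$.

Let $n=1$. The field $\partial_t=-\partial_v-\partial_{\bar v}$ gives $\pm e^\tau(q+o(1))$. All other generators, including $\partial_{x_1}=\partial_{\bar v}-\partial_v$, give $o(e^\tau)$. Hence $Z^{\rm tr}=0$. If $b=0$, the linear independence of $Q'$ and the $\eta_jq$ gives $Z=0$.

Let $n=2$. Near $\xi=\zeta(\tau)$ the mode of $\partial_v$ dominates all others, and near $\xi=-\zeta(\tau)$ the mode of $\partial_{\bar v}$ does. Hence $Z^{\rm tr}=0$. Suppose also $b=0$. The terms of size $e^{\zeta(\tau)}$ at these two places show that $Z$ contains no $N_j$ and no $\bar N_j$. The terms of size one then exclude $\partial_\xi$. If the coefficient of the dilation were non-zero, $\|\partial_\tau U_1\|_{L^2}$ would be integrable and $U_1$ would converge in $L^2$. This contradicts Lemma \ref{upgrade}, because $\zeta(\tau)\to\infty$.
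\end{proof}

\begin{prop}\label{solve}
There are bounded linear maps $\mathcal R:\cX\to\cX$ and $\mathcal Z:\cX\to\mathfrak z$ such that $\mathcal R\bG$ solves \eqref{lin} with zero data and source $\bG-\bF_{\mathcal Z\bG}$. For $Z\in\mathfrak z$ we have $\mathcal Z\bF_Z=Z$ and $\mathcal R\bF_Z=0$.
\end{prop}

\begin{proof}
Let $\bw_\bG$ be the solution with zero data and source $\bG$. Suppose that $Z\in\mathfrak z$ satisfies
\begin{align}\label{terminal}
\ell_{\tau_1}\big(\bw_\bG-\bW_Z\big)(\tau_1)=0
\end{align}
for a large $\tau_1$. We use Gronwall's inequality until $V$ becomes admissible and Proposition \ref{linear}(b) afterwards. This gives, uniformly in $\tau_1$,
\begin{align}\label{apriori}
\sup_{0\le\tau\le\tau_1}e^{\omega\tau}\|\bw_\bG-\bW_Z\|\lesssim\|\bG\|_\cX+|Z| .
\end{align}

We claim that \eqref{terminal} implies $|Z|\lesssim\|\bG\|_\cX$ for all large $\tau_1$. Otherwise there are sequences with $\tau_1\to\infty$, $\bG\to0$ and $|Z|=1$. Passing to the limit in \eqref{apriori} gives a unit vector $Z\in\mathfrak z$ with $\bW_Z\in\cX$, contrary to Lemma \ref{modes}.

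Taking $\bG=0$ in the claim shows that $Z\mapsto\ell_{\tau_1}\bW_Z(\tau_1)$ is injective. It is therefore bijective, since $\dim\mathfrak z=n(d+1)$. So \eqref{terminal} can be solved for every $\bG$. Letting $\tau_1\to\infty$ along a subsequence, we find $Z$ with
\[
|Z|+\|\bw_\bG-\bW_Z\|_\cX\lesssim\|\bG\|_\cX .
\]
By Lemma \ref{modes}, there is only one $Z\in\mathfrak z$ with $\bw_\bG-\bW_Z\in\cX$. This gives linearity and the last assertion.
\end{proof}

\subsection{Choice of the frame}
We identify translations with vectors. For small $b\in\mathfrak t$ and $Z\in\mathfrak z$ put
\[
\Theta_{b,Z}(X):=\Theta\big(b+Z^{\rm tr}+e^{Z^{\rm lin}}X\big).
\]

\begin{prop}\label{ift}
For $\tilde u[0]$ near $u[0]$ and small $b\in\mathfrak t$ there are $Z(b)\in\mathfrak z$ and $\bw(b)\in\cX$ such that $\bU+\bw(b)$ solves \eqref{system} for $\tilde u$ in the frame $\Theta_b:=\Theta_{b,Z(b)}$. They are smooth in $b$, and together with all $b$-derivatives they are continuous in $(\tilde u[0],b)$. For $\tilde u=u$ we have
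\[
Z(0)=0,\qquad\bw(0)=0,\qquad\partial_bZ^{\rm tr}(0)=0 .
\]
\end{prop}

\begin{proof}
By \eqref{algebra},
\[
\bN(\bw):=\big(0,(U_1+w_1)^p-U_1^p-pU_1^{p-1}w_1\big)
\]
is a continuous polynomial map $\cX\to\cX$ that vanishes to second order at $0$. By (F1), the difference $\bG:=\bF[\tilde u,\Theta_{b,Z}]-\bF[u,\Theta]\in\cX$ is smooth in $(b,Z)$, with derivatives that are continuous in the data. Consider the system
\[
\bw-\mathcal R\big(\bN(\bw)+\bG\big)=0,\qquad\mathcal Z\big(\bN(\bw)+\bG\big)=0 .
\]
For $\tilde u=u$ and $b=0$ it has the solution $(\bw,Z)=(0,0)$. By Proposition \ref{solve}, its derivative with respect to $(\bw,Z)$ at this point is the identity. The implicit function theorem provides $\bw(b)$ and $Z(b)$.

The second equation removes the correction to the source. Thus $\bU+\bw(b)$ solves \eqref{system} with source $\bF[\tilde u,\Theta_b]$ in the sense of Duhamel. By uniqueness it is the smooth solution from (F2), which is therefore global.

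For $\tilde u=u$, differentiate the equation at $b=0$ in a direction $b'\in\mathfrak t$. This gives $\bW_{b'+\partial_{b'}Z}=\partial_{b'}\bw\in\cX$, and Lemma \ref{modes} yields $\partial_{b'}Z^{\rm tr}=0$.
\end{proof}

It follows that $\tilde u_{\Theta_b}$ is defined on $K_{\Theta_b}$ and is unbounded near the origin. So the vertex $\Theta(b+Z^{\rm tr}(b))$ lies on $\tilde\Sigma$, and $\tilde u$ has the same profile in $\Theta_b$ as $u$ has in $\Theta$. In the frame $\Theta$, these vertices form a smooth graph over a fixed ball in $\mathfrak t$. For $\tilde u=u$ the graph is tangent to $\mathfrak t$ at the origin. By continuity it is spacelike once the neighbourhoods are small.

\begin{proof}[Proof of Theorem \ref{local}(i)]
For $n=1$ the vertices form a smooth spacelike hypersurface contained in $\tilde\Sigma$. Its projection covers a fixed neighbourhood $O$ of $x_0$, so above $O$ it coincides with $\tilde\Sigma$.

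Apply the tangency statement to $\tilde u$ and $\Theta_b$. It shows that the time axis of $\Theta_b$ is normal to $\tilde\Sigma$. These normals fill a neighbourhood of $X_0$. Along them $\varrho^a\tilde u\to\pm\kappa$ uniformly, where $\varrho$ is the proper time to $\tilde\Sigma$. It remains to note that $\varrho=(1+o(1))(\tilde T(x)-t)(1-|\nabla\tilde T(x)|^2)^{-1/2}$.
\end{proof}

\section{The blowup surface near a crease}

Now let $n=2$. Proposition \ref{ift} produces the crease, but it controls the solution only inside the light-cones of crease points. The rest of the blowup surface lies outside these cones. To reach it, we move the cone slightly to the future. The core of the new cone stays inside the old one, so Proposition \ref{linear}(a) controls the solution in the new cone.

For large $s$ let $R_s$ be the frame
\[
R_s(v,\bar v,y):=e^{-s}\big(e^{-\zeta(s)}v,\ e^{\zeta(s)}\bar v,\ y\big).
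\]
It acts by $(\tau,\xi,\eta)\mapsto(\tau+s,\xi+\zeta(s),\eta)$ and so magnifies the positive soliton in its rest frame.

\begin{prop}\label{sheet}
There is $\nu>0$ with the following property. Let $u_m[0]\to u[0]$, $b_m\to0$ and $s_m\to\infty$. Let $\Theta_m$ be the frame that Proposition \ref{ift} assigns to $u_m$ and $b_m$, and let $t=T_m(x)$ be the blowup surface of $u_m$ in the frame $\Theta_mR_{s_m}$. Then, for large $m$, the point above $x_*:=(\nu/2,0)$ is a positive ODE point, and
\[
T_m(x_*)\to0,\qquad\nabla T_m(x_*)\to0 .
\]
\end{prop}

\begin{proof}
Take $\varepsilon,R,C$ that work in Proposition \ref{linear} for both $n=1$ and $n=2$. We fix a small $\varepsilon_1>0$ depending on these constants, and then $\nu\ll\varepsilon_1e^{-R}$. Let $\bU_m$ solve \eqref{system} for $(u_m,\Theta_m)$. Then $\bU_m-\bU\to0$ in $\cX$.

\emph{Step 1: the shifted cone.} Put $h_m:=\nu e^{-s_m-\zeta(s_m)}$ and
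\[
\Theta_m'(v,\bar v,y):=\Theta_m(v-h_m,\bar v,y).
\]
Let $\bU'_m$ solve \eqref{system} for $(u_m,\Theta'_m)$. We claim that there is $\tau_0$ such that, for large $m$, this solution exists up to $\tau=s_m$ and
\begin{align}\label{trap}
\|\bU_m'-\bS_*\|\le\varepsilon_1\qquad\text{on }[\tau_0,s_m].
\end{align}

Let $(\tau,\xi,\eta)$ lie in the core, with $\tau_0\le\tau\le s_m$. Since $\zeta$ is increasing,
\[
h_m/v=h_me^{\tau+\xi}\le\nu e^R\le\tfrac12 .
\]
Put $\vartheta:=-\frac12\log(1-h_m/v)=O(\nu e^R)$. Then $|e^\vartheta\eta|<1$ and
\[
U'_{m,1}(\tau,\xi,\eta)=e^{a\vartheta}\,U_{m,1}(\tau+\vartheta,\xi+\vartheta,e^\vartheta\eta).
\]
For $\bw=\bU'_m-\bS_*$ we therefore have
\[
\rho\lesssim\nu e^R+\sup_{\tau\ge\tau_0}\|\bU_m-\bS_*\| .
\]
Moreover $\Theta'_m\to\Theta$, so $\bU'_m\to\bU$ on $[0,\tau_0]$. Apply Proposition \ref{linear}(a) with $\varpi=1$. As long as $\|\bw\|\le\varepsilon_1$, the first term in \eqref{Gbound} is absorbed and
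\[
\|\bw\|\lesssim\nu e^R+\sup_{\tau\ge\tau_0}\big(\mathcal E+\|\bU-\bS_*\|\big)+o(1)\qquad\text{as }m\to\infty .
\]
By Lemma \ref{upgrade}, this gives $\|\bw\|\le\varepsilon_1/2$ if $\tau_0$ and then $m$ are large. A continuity argument and (F2) prove \eqref{trap}.

\emph{Step 2: the limit.} By Lemma \ref{smooth}, a subsequence of $\bU'_m(\tau+s_m,\xi+\zeta(s_m),\eta)$ converges locally on $\{\tau\le0\}$, with all derivatives. The limit $\bU_\infty$ solves the equation in \eqref{system} without source, and all its derivatives are bounded in $\cH$. The negative soliton escapes to $\xi=-\infty$, and $\zeta(\tau+s_m)-\zeta(s_m)\to0$. So Fatou's lemma gives $\|\bU_\infty-(Q,aQ)\|\le\varepsilon_1$.

Let $u^*_m$ denote $u_m$ in the frame $\Theta_mR_{s_m}$. Lemma \ref{upgrade} and $\bU_m-\bU\to0$ show that $u_m^*\to\kappa(-t)^{-a}$ locally uniformly in $K$. The frame $\Theta'_mR_{s_m}$ differs from $\Theta_mR_{s_m}$ by the translation $v\mapsto v-\nu$. In the translated coordinates, $\kappa(-t)^{-a}$ corresponds to the solution $\bU_\nu$ with first component
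\[
\kappa\big(\cosh\xi-\tfrac\nu2e^\tau\big)^{-a}.
\]
It satisfies $\|\bU_\nu-(Q,aQ)\|\lesssim\nu$ for $\tau\le0$.

As in Step 1, the core $\{\tau\le0,\ |\xi|\le R,\ |\eta|\le\frac12\}$ of the translated cone lies in $K$. Hence the first component of $\bU_\infty-\bU_\nu$ vanishes there. This difference solves \eqref{lin} with $\bG=0$ and a potential that is admissible for $n=1$. Proposition \ref{linear}(a) gives
\[
\|(\bU_\infty-\bU_\nu)(\tau)\|\lesssim e^{-\omega(\tau-\tau')}\qquad\text{for all }\tau'\le\tau\le0 .
\]
Letting $\tau'\to-\infty$, we find $\bU_\infty=\bU_\nu$. The limit is thus independent of the subsequence, and $u^*_m\to\kappa(-t)^{-a}$ in $C^\infty_{\rm loc}$ on
\[
G:=\big\{v+\nu>0,\ \ (v+\nu)\bar v>\max(1,|y|^2)\big\}.
\]

\emph{Step 3: a new Cauchy problem.} Consider the closed backward light-cone of the point $(0,x_*)$. Its section at $t=-1/\nu$ is described by
\[
v_1:=v+\tfrac\nu2\ge0,\qquad v_2:=\bar v-\tfrac\nu2\ge0,\qquad v_1+v_2=\tfrac2\nu,\qquad v_1v_2\ge|y|^2 .
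\]
On this section $(v+\nu)\bar v=v_1v_2+1+\nu^2/4$. So the section, and a slightly larger closed ball in the slice, lie in $G$.

We cut off the difference between the data of $u_m^*$ and those of $\kappa(-t)^{-a}$ within this larger ball, leaving it unchanged near the section. The resulting data converge to those of the ODE blowup. By finite speed of propagation and maximality, the solution and its domain are unchanged near $(0,x_*)$. The proposition now follows from Theorem \ref{local}(i), applied to $\kappa(-t)^{-a}$ at $(0,x_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(ii)]
Let $\tilde\Gamma$ be the set of vertices of the frames $\Theta_b$. By Section \ref{sec:sym}, it is a smooth spacelike graph of crease points, with the stated continuity and tangency. Estimate \eqref{rate} holds because $\|\bw(b)\|_\cX$ is small.

Proposition \ref{sheet} holds for all sequences. Hence there is $s_0$ such that, for all data near $u[0]$, all small $b$ and all $s\ge s_0$, the blowup surface in the frame $\Theta_bR_s$ contains a positive ODE point $(t_s,x_*)$ with $|t_s|\le\nu/4$. The number $t_s$ is continuous in $s$, since it marks the intersection of a Lipschitz achronal graph with a timelike line that moves continuously. In the frame $\Theta_b$, this point has $y=0$ and
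\[
x_1=\tfrac12e^{-s}\Big(e^{\zeta(s)}\big(\tfrac\nu2-t_s\big)+e^{-\zeta(s)}\big(\tfrac\nu2+t_s\big)\Big).
\]
As $s$ runs through $[s_0,\infty)$, these values cover an interval $(0,r_0]$ that does not depend on the data or on $b$. Thus, in the frame $\Theta_b$, every point of the blowup surface with $y=0$ and $0<x_1\le r_0$ is a positive ODE point.

The map $u\mapsto-u(t,-x_1,y)$ preserves $S_*$. The same argument therefore gives negative ODE points for $-r_0\le x_1<0$.

For $\tilde u=u$, the map $(t,x_1,b)\mapsto\Theta_b(t,x_1,0)$ has invertible derivative at the origin, and it depends continuously on the data in $C^1$. So it provides coordinates on a fixed neighbourhood of $X_0$. This accounts for all points of $\tilde\Sigma_O$ if $O$ and $\mathcal V$ are small.

Finally, take $\tilde u=u$ and $b=0$. In the frame $\Theta R_s$, the trace of $\Sigma$ on $\{y=0\}$ has slope $dv/d\bar v=-1+o(1)$ at $(t_s,x_*)$. In the frame $\Theta$ the slope is thus $-(1+o(1))e^{-2\zeta(s)}$, that is,
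\[
\partial_{x_1}T_\Theta(x_1,0)=-1+(2+o(1))(c_ps)^{-1/a},\qquad s=(1+o(1))|\log x_1| .
\]
Integration gives \eqref{corner} for $x_1>0$, and the other side is symmetric. In particular, $\Sigma$ contains a curve that leaves $X_0$ in a past null direction. So every crease point is characteristic, and by (i) it is not an ODE point. Hence $\tilde\Sigma_O$ contains no crease points outside $\tilde\Gamma$.
\end{proof}

\section{Proof of the main theorem}

\subsection{One-dimensional solutions}
We use the following classification from \cite{MZ07,MZ08,MZ12a,MZ12b,CZ}. It is collected in statements (ii)--(iv) and Theorem 1 in the introduction of \cite{CZ}. We have rewritten it in the variable $\xi$, in which the norm of the space $\cH_0$ used there is equivalent to that of $H^1(\R)$.

\begin{theorem}[Merle--Zaag, C\^ote--Zaag]\label{MZ}
Let $d=1$, let $u$ be a blowup solution with data in the uniformly local energy space, and translate a point of $\Sigma$ to the origin. Then $u$ is defined near every point of $\overline K\setminus\{0\}$ after the initial time. There are $n\ge1$, alternating signs $\epsilon_i$ and $\zeta_0\in\R$ such that, with
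\[
\zeta_i(s)=\frac1a\Big(i-\frac{n+1}2\Big)\log s+\alpha_{i,n}+\zeta_0,
\]
we have
\[
\Big\|\sigma^au\big|_{t=-e^{-s}}-\sum_{i=1}^n\epsilon_iQ(\cdot-\zeta_i(s))\Big\|_{H^1(\R_\xi)}\to0\qquad\text{as }s\to\infty .
\]
The constants $\alpha_{i,n}$ depend only on $i,n,p$ and satisfy $\sum_i\alpha_{i,n}=0$. The point is non-characteristic if and only if $n=1$.
\end{theorem}

The constant in \eqref{Sstar} is $c_p:=e^{2a\alpha_{2,2}}$. By finite speed of propagation and persistence of regularity, the theorem applies to all smooth data.

\begin{lemma}\label{oned}
For smooth data, the solution in Theorem \ref{MZ} has the profile $S=\sum_i\epsilon_iQ(\xi-\zeta_i(\tau))$. Regarded as a solution in any dimension $d$, it has ODE points where $n=1$ and crease points where $n=2$.
\end{lemma}

\begin{proof}
At the point $(\tau,\xi)$ we have $s=\tau-\log\cosh\xi$. Given $\varepsilon>0$, there is $s_\varepsilon\ge1$ such that $|\sigma^au-S(s,\xi)|\le\varepsilon$ for $s\ge s_\varepsilon$. In this region $S(s,\xi)-S(\tau,\xi)\to0$ uniformly as $\tau\to\infty$. Indeed, if $|\xi|\le\sqrt\tau$, then $\zeta_i(s)-\zeta_i(\tau)\to0$, and otherwise both terms tend to zero.

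For $s\le s_\varepsilon$ the function $u$ is bounded and $|\xi|\ge\tau-s_\varepsilon$. So $\sigma^au$ and $S(\tau,\xi)$ both tend to zero there. This proves the first assertion.

A boost removes $\zeta_0$, and for $n=2$ a reflection fixes the order of the signs. By uniqueness, the maximal solution in $d$ dimensions with data independent of $y$ is the one-dimensional solution.
\end{proof}

The next two lemmas use the positivity of the one-dimensional fundamental solution, as in \cite{CF}. A solution of the linearized equation satisfies
\begin{align}\label{positive}
\phi=\phi_{\rm free}+\frac12\iint pu^{p-1}\phi,
\end{align}
where $\phi_{\rm free}$ is the free wave with the same data and the integral is over the backward light-cone. By iteration, $\phi_{\rm free}\ge0$ in a cone implies $\phi\ge\phi_{\rm free}$ there.

\begin{lemma}\label{affine}
Let $d=1$ and $c\in\R$. The solution with data $(x,c)$ blows up. Its blowup curve contains exactly one crease point, and all other points are ODE points.
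\end{lemma}

\begin{proof}
Rescale around $x_0$ at the scale $r=|x_0|^{-1/a}$. As $x_0\to\pm\infty$, the rescaled data tend to $(\pm1,0)$. The solutions with these data are constant in space and have only ODE points, of sign $\pm$. By Theorem \ref{local}(i), $u$ blows up, with positive ODE points far to the right and negative ones far to the left.

By \eqref{positive} we have $\partial_xu\ge1$. So $u$ changes sign at most once on each slice of a light-cone, and only from negative to positive. Hence $n\le2$ everywhere, and if $n=2$ the positive soliton is on the right. By Lemma \ref{oned} and Theorem \ref{local}, crease points are isolated, the sign of the ODE points is constant between them, and it passes from negative to positive at each of them. Therefore there is exactly one.
\end{proof}

\begin{lemma}\label{countable}
Let $d=1$ and let $u^s$ be the solution with smooth data $(f+s,g)$. There are only countably many $s\in\R$ for which $u^s$ has a point with $n\ge3$.
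\end{lemma}

\begin{proof}
Suppose there are uncountably many. For each such $s$ choose a point $X^s$ with $n\ge3$. Let $S^s$ be its profile and $\zeta_0^s$ the constant in Theorem \ref{MZ}. Choose rational $\lambda$ and $\delta$ as in Section \ref{sec:system}, and let $\bU^s$ solve \eqref{system} in the frame $X\mapsto X^s+\lambda X$. Fix a small $\varepsilon_2=\varepsilon_2(n)>0$. By Lemmas \ref{oned} and \ref{upgrade}, there is a large integer $\tau_0$ such that $\|\bU^s-\bS^s\|\le\varepsilon_2$ for $\tau\ge\tau_0$.

Uncountably many $s$ share the same $n$, signs, $\lambda$, $\delta$ and $\tau_0$. An uncountable subset of $\R^4$ contains one of its accumulation points. So among these values there are $s_m\ne s$ with
\[
(s_m,X^{s_m},\zeta_0^{s_m})\to(s,X^s,\zeta^s_0).
\]
Put
\[
\bw_m:=\frac{\bU^{s_m}-\bU^s}{|s_m-s|+|X^{s_m}-X^s|}.
\]
For large $m$ and $\tau\ge\tau_0$, this solves \eqref{lin} with a potential that is admissible for the centres of $S^s$. By (F1) and (F2), the source and $\bw_m(\tau_0)$ are bounded uniformly in $m$. Each $\bw_m$ is also bounded in $\tau$. So Proposition \ref{linear}(b), with $\gamma=\frac12$ and $\tau_1\to\infty$, gives $\|\bw_m(\tau)\|\lesssim e^{\tau/2}$ uniformly in $m$.

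Write $u$ for $u^s$ and $\phi$ for $\partial_su^s$, both in the chosen frame. Passing to a subsequence, we obtain $(\alpha,\beta_+,\beta_-)\ne0$ such that, near the vertex,
\begin{align}\label{slow}
\sigma^a\big|\alpha\phi+\beta_+\partial_vu+\beta_-\partial_{\bar v}u\big|\lesssim e^{\tau/2}.
\end{align}
The free part of $\phi$ is a positive constant, and the free parts of $\partial_vu$ and $\partial_{\bar v}u$ are bounded in the cone. Thus \eqref{positive} gives $|\partial_vu|+|\partial_{\bar v}u|\lesssim\phi$. By \eqref{table}, which holds for any profile,
\[
I_i:=e^{-\tau}\int_{|\xi-\zeta_i|<1}\sigma^a\phi\,d\xi\gtrsim e^{|\zeta_i|}.
\]
With $c_0:=\frac12\int_{-1}^1q$, estimates \eqref{slow} and \eqref{table} give
\[
\alpha I_i=c_0\,\epsilon_i\big(\beta_+e^{\zeta_i}+\beta_-e^{-\zeta_i}\big)+o\big(e^{|\zeta_i|}\big),\qquad1\le i\le n .
\]
If $\alpha=0$, the cases $i=n$ and $i=1$ give $\beta_+=\beta_-=0$, which is excluded. If $\alpha\ne0$, then for large $\tau$ the function $\beta_+e^\xi+\beta_-e^{-\xi}$ has alternating signs at $\zeta_1<\dots<\zeta_n$. But this function changes sign at most once, which contradicts $n\ge3$.
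\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $\mathbb T^d$ by finitely many of the neighbourhoods in Theorem \ref{local}. This shows that $\mathcal O$ is open and that $\mathcal S$ varies continuously. Part (b) follows from Lemmas \ref{oned} and \ref{countable}.

For (a), let $u_A$ be the solution with data $(Af,Ag)$. Take any sequences $A_m\to\infty$ and $x_m\in\mathbb T^d$. Define $r_m>0$ by
\[
A_m\big(r_m^a|f(x_m)|+r_m^{a+1}|\nabla f(x_m)|\big)=1 .
\]
Since $|f|+|\nabla f|$ is bounded below, $r_m\to0$ and $A_mr_m^{a+1}\lesssim1$. The rescaled solutions $r_m^au_{A_m}(r_mt,x_m+r_mx)$ have the data
\[
\big(A_mr_m^af(x_m+r_mx),\ A_mr_m^{a+1}g(x_m+r_mx)\big).
\]
Along a subsequence, these converge in $C^\infty(\R^d)^2$ to $(\alpha+\beta\cdot x,\,c)$ with $|\alpha|+|\beta|=1$. There are two cases.

If $\beta=0$, then $A_mr_m^{a+1}(|f|+|\nabla f|)(x_m)\to0$, and so $c=0$. The limiting solution is constant in space and has only ODE points.

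If $\beta\ne0$, a rotation, a translation and a dilation reduce the limiting data to those of Lemma \ref{affine}. The limiting solution has crease points above exactly one hyperplane orthogonal to $\beta$, and ODE points elsewhere.

In both cases Theorem \ref{local} shows that, for large $m$, the solution $u_{A_m}$ blows up and the point above $x_m$ is an ODE point or a crease point. The sequences were arbitrary. Hence $(Af,Ag)\in\mathcal O$ for all large $A$.

If $x_m$ lies in the hypersurface $\mathcal S$ of $u_{A_m}$ for all $m$, only the second case can occur. Then $r_m\simeq A_m^{-1/(a+1)}$ and $|f(x_m)|\lesssim r_m$. So $\mathcal S$ lies within distance $O(A^{-1/(a+1)})$ of $\{f=0\}$.

Conversely, let $f(x_m)=0$. Then $|\beta|=1$. By Theorem \ref{local}, the rescaled hypersurfaces $\mathcal S$ converge smoothly on compact sets, as single graphs, to a hyperplane parallel to the limiting tangent plane of $\{f=0\}$. For large $A$, every short normal segment of $\{f=0\}$ therefore meets $\mathcal S$ exactly once, and transversally. Since $\frac1{a+1}=\frac{p-1}{p+1}$, the proof is complete.
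\end{proof}

\end{document}
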